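# Non-linear symplectic quasi-states on the four-torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Entov and Polterovich asked whether the standard symplectic four-torus admits a non-linear symplectic quasi-state. We prove that it does. In fact it carries a family of pairwise distinct, Hamiltonian-invariant, dispersion-free quasi-states, parametrized by its own points. The construction applies to every closed locally symmetric Kähler surface of non-positive curvature. It does not use quantum homology. It rests on a self-dual action selector for antiperiodic orbits in the universal cover.

## 1. Introduction

Let $(M,\omega)$ be a closed connected symplectic manifold. Following [EP2], a *symplectic quasi-state* is a functional $\zeta:C(M)\to\mathbb R$ such that

- $\zeta(1)=1$;
- $\zeta(F)\le\zeta(G)$ whenever $F\le G$;
- $\zeta(F+\lambda G)=\zeta(F)+\lambda\zeta(G)$ for all $\lambda\in\mathbb R$ and all smooth $F,G$ with $\{F,G\}=0$.

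Probability measures are the linear examples. The basic problem of the theory is to decide where non-linear ones exist.

### Previous results

On surfaces, non-linear examples are supplied by Aarnes's theory [A, EP1]. On closed manifolds of dimension at least four, all previously known examples derive from the Floer-theoretic construction of Entov and Polterovich [EP1]. That construction requires a field summand in the (possibly deformed) quantum homology. Through work of Entov–Polterovich, Ostrover, McDuff, Usher and Fukaya–Oh–Ohta–Ono, it covers projective spaces, toric manifolds and suitable blow-ups [EP2, O, U, FOOO]. Eliashberg and Polterovich showed that it gives two different quasi-states on $S^2\times S^2$, carried by disjoint Lagrangians [ElP].

If $\omega$ vanishes on $\pi_2(M)$, there is no field summand. In 2007 Entov and Polterovich raised the question of whether $\mathbb T^4$ has a non-linear symplectic quasi-state [EP2, §1]. In November 2026 Dickstein recorded it as still open, both for $\mathbb T^4$ and for closed symplectically aspherical manifolds of dimension greater than two in general [D, §1.1].

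The partial results were negative. Aarnes's construction on manifolds with $H^1=0$ gives no non-linear symplectic quasi-state in dimension at least four [DZ]. Certain irrational four-tori have no quasi-state that both vanishes on functions with displaceable support and satisfies the Poisson bracket inequality of [EPZ]; see [D].

### New results

**Theorem A.** *Let $(M,\omega)$ be a closed connected Kähler manifold of real dimension four which is locally symmetric and has non-positive sectional curvature. Then $M$ has a non-linear symplectic quasi-state $\zeta$ such that:*

1. *$\zeta(F^2)=\zeta(F)^2$ for all $F$ (that is, $\zeta$ is dispersion-free);*
2. *$\zeta(F\circ\theta)=\zeta(F)$ for all $\theta\in\operatorname{Ham}(M)$;*
3. *$\zeta(F)=0$ if $F$ has displaceable support.*

The theorem covers $\mathbb T^4$ with any translation-invariant symplectic form. It also covers all products of two closed surfaces of positive genus, and all smooth compact quotients of the bidisc or the complex ball.

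A *character* of a torus is a continuous homomorphism to $\mathbb R/\mathbb Z$. The Poisson bracket of two characters is a constant.

**Theorem B.** *Let $M=\mathbb T^4$ with a translation-invariant symplectic form. There are quasi-states $\zeta_x$, $x\in M$, as in Theorem A, with the following properties.*

1. *If $\ell=(\ell_1,\dots,\ell_m)$ is a tuple of Poisson commuting characters, then $\zeta_x(f\circ\ell)=f(\ell(x))$ for every continuous $f$.*
2. *The map $\nu\mapsto\int\zeta_x\,d\nu(x)$ is an affine injection from the probability measures on $M$ into the non-linear symplectic quasi-states. Haar measure gives a $\operatorname{Symp}_0(M)$-invariant quasi-state.*
3. *Suppose that $\{a,c\}/\{b,c\}$ is irrational for some characters $a,b,c$. Then there are smooth $F_j,G:M\to[-1,1]$ with $\|\{F_j,G\}\|_\infty\to0$ and*
$$\zeta_0(F_j)+\zeta_0(G)-\zeta_0(F_j+G)\ge\tfrac12 .$$

By (3), the Poisson bracket inequality is not a consequence of the axioms, even together with the properties in Theorem A. This agrees with the obstruction in [D].

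A smooth map $\Phi:M\to\mathbb R^m$ is *involutive* if its components Poisson commute.

**Corollary C.** *On a manifold as in Theorem A one can choose a fibre $K_\Phi$ of every involutive map $\Phi$ so that*
$$\theta(K_\Phi)\cap K_\Psi\ne\varnothing$$
*for all involutive $\Phi,\Psi$ and all $\theta\in\operatorname{Ham}(M)$.*

The case $\Phi=\Psi$ recovers the non-displaceable fibre theorem of [EP1] for these manifolds.

### Method

The universal cover of $M$ is symplectomorphic to $\mathbb C^2$. On paths with $y(1)=-y(0)$, the symplectic area is a non-degenerate quadratic form. The action functional therefore has a single distinguished min-max value $u(H)$, and duality gives $u(-H)=-u(H)$. This identity replaces the field summand.

From $u$ we define *small* subsets of $M$. Disjoint unions of small sets are small, and two small sets cannot cover $M$ (§3). We then show that generic Liouville tori do not affect smallness (§4). A checkerboard argument shows that every involutive map to $\mathbb R^2$ has exactly one fibre that is not small. This fibre defines $\zeta$ (§5).

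Several ideas are borrowed. Action selectors go back to Viterbo [Vi] and Hofer–Zehnder [HZ]. The Mayer–Vietoris approach to max inequalities comes from Humilière–Le Roux–Seyfaddini [HLS]; see also [Va]. Lemma 3.1 is a variant of Struwe's monotonicity trick [S]. The checkerboard argument adapts the dimension theory of quasi-measures [W].

Apart from textbook results, the proof uses one deep theorem.

**Theorem** (Dimitroglou Rizell–Goodman–Ivrii [DGI, Theorem B]). *Every closed exact Lagrangian submanifold of $T^*\mathbb T^2$ is Hamiltonian isotopic to the zero section.*

Dimension four is used in §4, and we do not settle the case of $\mathbb T^{2n}$ with $n\ge3$. We fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$ throughout, and do not claim that $\zeta$ is independent of it.

## 2. A self-dual action selector

### Setting

Write $\pi:W\to M=W/\Gamma$ for the universal cover. Up to rescaling the factors, $W$ is one of $\mathbb C^2$, $\mathbb B^1\times\mathbb C$, $\mathbb B^1\times\mathbb B^1$, $\mathbb B^2$. Here $\mathbb B^k$ is the unit ball with its complex hyperbolic metric.

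Fix a base point of $W$, to be specified in §4, and move it to $0$ by a holomorphic isometry of each factor. Let $\lambda_0$ be the radial primitive of the standard form on $\mathbb C^k$. The Kähler form of $\mathbb B^k$ is a positive multiple of $d\big(\lambda_0/(1-|z|^2)\big)$. Hence a multiple of $z\mapsto z/\sqrt{1-|z|^2}$ is a symplectomorphism $\mathbb B^k\to\mathbb C^k$ (compare [M]).

We use these radial maps to identify $W$ symplectically with $\mathbb C^2$. The geodesic symmetry at the base point becomes $y\mapsto-y$, so $0$ is the geodesic midpoint of $y$ and $-y$.

Distances and the norm $|dH|$ refer to the symmetric metric unless stated otherwise. The symbols $\nabla$ and $\langle\cdot,\cdot\rangle$ are Euclidean, and $X_H=i\nabla H$.

Call $H\in C^\infty(W)$ *admissible* if $H$ and $|dH|$ are bounded. A smooth family $H_s$, $s\in[0,1]$, is admissible if these bounds are uniform in $s$. A *chord* of $H$ is a path $y:[0,1]\to W$ with
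$$\dot y=X_H(y),\qquad y(1)=-y(0).$$
Put
$$Q(y)=\tfrac12\int_0^1\langle i\dot y,y\rangle\,dt,\qquad \mathcal A_H(y)=Q(y)+\int_0^1H(y)\,dt .$$
A chord has length at most $\sup|dH|$, and $0$ is the midpoint of its endpoints. Therefore
$$\text{every chord of }H\text{ lies in the closed ball of radius }\sup|dH|\text{ about }0. \tag{1}$$

**Proposition 2.1.** *There is a real-valued function $u$ on admissible Hamiltonians with the following properties.*

**(a)** *$u(-H)=-u(H)$.*

**(b)** *Let $H_s$ be an admissible family and $J\subset\mathbb R$ a closed interval, possibly unbounded. Suppose that*
$$\int_0^1(\partial_sH_s)(y)\,dt\in J$$
*for every $s$ and every chord $y$ of $H_s$ with $\mathcal A_{H_s}(y)=u(H_s)$. Then $u(H_1)-u(H_0)\in J$.*

**(c)** *If $F,G\ge0$ have disjoint supports, then $u(F+G)\le\max(u(F),u(G))$.*

Applying (b) to linear families shows that $u$ is monotone and that $u(H+c)=u(H)+c$ for constants $c$.

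### Finite-dimensional min-max

Let $Q$ be a non-degenerate indefinite quadratic form of index $j$ on a Euclidean space $E$. Let $f$ be smooth, with $f-Q$ and its gradient bounded. Then $f$ satisfies the Palais–Smale condition.

Put $E^-=\{Q<-R\}$ with $R$ large, so that $H_j(E,E^-;\mathbb Z/2)=\mathbb Z/2$. Let $c(f)$ be the infimum, over relative cycles representing the generator, of the maximum of $f$ on the cycle. The following facts are standard (see [Vi, §2], with the base a point):

- $c(f)$ is a critical value of $f$ and does not depend on $R$;
- $c$ is monotone and $1$-Lipschitz in the uniform norm, and $c(Q)=0$;
- $c(-f)=-c(f)$, by Alexander duality.

**Lemma 2.2.** *Let $f_s$, $s\in[0,1]$, be a smooth family of such functions, with uniform bounds and with $\partial_sf_s$ bounded. Let $J$ be a closed interval. Suppose that $\partial_sf_s(y)\in J$ whenever $y$ is a critical point of $f_s$ at level $c(f_s)$. Then $c(f_1)-c(f_0)\in J$.*

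*Proof.* By duality it suffices to treat $J=(-\infty,m]$. Fix $s<1$ and $\varepsilon>0$, and put $c=c(f_s)$. The critical set of $f_s$ at level $c$ is compact. Choose a neighbourhood $O$ of it on which $\partial_{s'}f_{s'}<m+\varepsilon$ for all $s'$ near $s$.

The deformation lemma [S, Theorem II.3.4] gives $\varepsilon_0>0$ and a deformation which fixes $E^-$, does not increase $f_s$, and carries $\{f_s<c+\varepsilon_0\}$ into $O\cup\{f_s<c-\varepsilon_0\}$. For small $\delta>0$, apply it to a representing cycle on which $f_s\le c+\delta^2$. Evaluating $f_{s+\delta}$ on the resulting cycle gives
$$c(f_{s+\delta})\le c+\delta^2+(m+\varepsilon)\delta .$$
So the Lipschitz function $s\mapsto c(f_s)$ has upper right derivative at most $m$ everywhere. ∎

### Proof of Proposition 2.1

**Step 1: definition for compactly supported $H$.** Let $E_N$ be the span of the paths $e^{i\pi kt}v$, where $v\in\mathbb C^2$, $k$ is odd and $|k|\le N$. These paths are antiperiodic. The functions $e^{i\pi kt}$, $k$ odd, form an orthonormal basis of $L^2([0,1],\mathbb C)$. The form $Q$ is diagonal in this basis, with $Q(e^{i\pi kt}v)=-\pi k|v|^2/2$. So $Q$ is non-degenerate on $E_N$. Set
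$$c_N(H)=c(\mathcal A_H|_{E_N}),\qquad u(H)=\lim_{N\to\mathcal U}c_N(H).$$
The limit is finite because $|c_N(H)|\le\sup|H|$.

The reversal $y(t)\mapsto y(1-t)$ preserves $E_N$ and $\int H(y)\,dt$, and changes the sign of $Q$. It thus carries $\mathcal A_{-H}$ to $-\mathcal A_H$. This proves (a).

**Step 2: compactness.** Let $N\to\infty$ along a sequence, and let $H_N\to H$ in $C^1$, with supports in a fixed compact set. Let $y_N$ be a critical point of $\mathcal A_{H_N}|_{E_N}$. We claim that a subsequence of $y_N$ converges in $W^{1,2}$ to a chord of $H$.

The critical point equation is
$$\dot y_N=i\operatorname{pr}_N\nabla H_N(y_N),$$
where $\operatorname{pr}_N$ is the $L^2$-projection to $E_N$. So $\dot y_N$ is bounded in $L^2$. Also $y_N(0)=-\frac12\int\dot y_N\,dt$ is bounded. Hence a subsequence converges uniformly to an antiperiodic path $y$. Since $\operatorname{pr}_N\to\mathrm{id}$ strongly, $\dot y_N\to i\nabla H(y)$ in $L^2$. This proves the claim. In particular the actions converge.

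**Step 3: proof of (b) for compactly supported families.** The functions $s\mapsto c_N(H_s)$ are uniformly Lipschitz. They therefore converge uniformly to $u(H_s)$ along some sequence $N\to\infty$.

Fix $\varepsilon>0$. For large $N$ in this sequence, the hypothesis of Lemma 2.2 holds for $\mathcal A_{H_s}|_{E_N}$ and the closed $\varepsilon$-neighbourhood of $J$. Otherwise Step 2 would give a parameter $s$ and a chord of $H_s$, of action $u(H_s)$, violating the hypothesis of (b). Apply Lemma 2.2, let $N\to\infty$, and then let $\varepsilon\to0$.

**Step 4: proof of (c) for compactly supported $F,G$.** On $E_N$ put
$$a(y)=\int F(y)\,dt,\qquad b(y)=\int G(y)\,dt,\qquad \mu=\tfrac12\Big(a+b-\sqrt{(a-b)^2+N^{-2}}\Big).$$
Then $\min(a,b)-1/N\le\mu\le\min(a,b)$. Moreover $d\mu=\alpha\,da+\beta\,db$, where
$$\alpha=\tfrac12\Big(1-\frac{a-b}{\sqrt{(a-b)^2+N^{-2}}}\Big)\in[0,1],\qquad\beta=1-\alpha .$$
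Along a chord $y$ of any linear combination of $F$ and $G$, both $F$ and $G$ are constant. Hence
$$\min(a(y),b(y))=0. \tag{2}$$

*Claim 1: $c(Q+a+b)-c(Q+a+b-\mu)\to0$ as $N\to\infty$.*

For $s\in[0,1]$, a critical point of $Q+a+b-s\mu$ is a critical point of $\mathcal A_{(1-s\alpha)F+(1-s\beta)G}|_{E_N}$, with $\alpha,\beta$ evaluated at that point. By Step 2 and (2), $\mu$ tends to zero uniformly on these critical points. Lemma 2.2 gives the claim.

*Claim 2: the critical values of $Q+\mu$ tend to zero uniformly as $N\to\infty$.*

Let $y_N$ be critical points, with coefficients $\alpha_N,\beta_N$. After passing to a subsequence, the coefficients converge to some $\alpha_\infty,\beta_\infty$, and $y_N$ converges to a chord $y$ of $\alpha_\infty F+\beta_\infty G$.

If $a(y)>0$, then $b(y)=0$, so $\alpha_\infty=0$. Then $y$ is a chord of $G$ lying outside $\operatorname{supp}G$, and so is constant. The case $b(y)>0$ is symmetric. If $a(y)=b(y)=0$, then $y$ consists of minimum points of both $F$ and $G$, and is again constant. In every case $Q(y)=0$. Together with (2), this proves the claim.

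Now fix $z>\max(u(F),u(G))$. Since $F,G\ge0$, we have $z>0$. Put
$$X_z=\{Q+a<z\},\qquad Y_z=\{Q+b<z\},\qquad z'=z+1/N .$$
For $\mathcal U$-almost all $N$, the generator of $H_j(E_N,E_N^-)$ lifts to both $H_j(X_z,E_N^-)$ and $H_j(Y_z,E_N^-)$. By Claim 2, for large $N$ the inclusion $\{Q+\mu<z\}\subset E_N$ is a homotopy equivalence. Since
$$X_z\cup Y_z\subset\{Q+\mu<z\}\subset X_{z'}\cup Y_{z'},$$
the two lifts have the same image in $H_j(X_{z'}\cup Y_{z'},E_N^-)$. By Mayer–Vietoris, the generator lifts to $H_j(X_{z'}\cap Y_{z'},E_N^-)$.

On $X_{z'}\cap Y_{z'}$ we have $Q+a+b-\mu<z+2/N$. Claim 1 now gives $u(F+G)\le z$, which proves (c).

**Step 5: general admissible $H$.** Choose compactly supported $\chi_r:W\to[0,1]$, equal to $1$ on the ball of radius $r$, with $|d\chi_r|\le1$. Put $r_0=\sup|H|+\sup|dH|$ and take $r,r'>r_0$.

By (1), all chords of convex combinations of $\chi_rH$ and $\chi_{r'}H$ lie in the ball of radius $r_0$. Near that ball both functions equal $H$. So (b) gives $u(\chi_rH)=u(\chi_{r'}H)$, and we define $u(H)$ to be this number. The functions $H$ and $\chi_rH$ have the same chords, with the same actions. Properties (a)–(c) follow by using one sufficiently large $r$ for all the functions involved. ∎

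### Conjugation

Call a Hamiltonian isotopy $\theta_s$ of $W$, $s\in[0,1]$, *tame* if it is generated by a uniformly bounded Hamiltonian $G_s$ and the differentials of $\theta_s^{\pm1}$ are uniformly bounded. We also call $\theta=\theta_1$ tame. Lifts of Hamiltonian isotopies of $M$ are tame.

**Lemma 2.3.** *If $\theta$ is tame, there is a constant $C_\theta$ such that $|u(H\circ\theta^{-1})-u(H)|\le C_\theta$ for all admissible $H$.*

*Proof.* The family $H_s=H\circ\theta_s^{-1}$ is admissible, and
$$\partial_sH_s=-dH_s(X_{G_s})=dG_s(X_{H_s}).$$
The integral of this function along a chord $y$ of $H_s$ is $G_s(y(1))-G_s(y(0))$. By (b) we may take $C_\theta=2\sup|G|$. ∎

## 3. Small and large sets

We regard functions on $M$ as admissible functions on $W$. For $F\in C^\infty(M)$ put
$$U(F)=\lim_{k\to\mathcal U}u(kF)\in[-\infty,+\infty].$$
Note that we do not divide by $k$. The functional $U$ is monotone and odd.

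A *test function* for a compact set $A\subset M$ is a smooth function $F:M\to[-1,1]$ equal to $1$ near $A$. Call $A$ **small** if it has a test function with $U(F)<+\infty$. Otherwise call it **large**.

**Lemma 3.1.** *A small set has a test function with $U(F)=-\infty$.*

*Proof.* Let $G$ be a test function for $A$ with $U(G)<+\infty$. Choose a smooth $h:M\to[0,2]$ equal to $2$ near $A$ and to $0$ outside $\{G=1\}$. Choose a smooth $\rho:\mathbb R\to[-1,1]$ with $\rho=-1$ on $(-\infty,0]$, $\rho=1$ on $[1,\infty)$, and $\rho'>0$ on $(0,1)$. Put
$$F_s=\rho(h-s),\qquad s\in[0,1].$$
These are test functions for $A$, and $F_1\le F_s\le G$.

Suppose that $U(F_1)>-\infty$. Then there is a constant $C$ such that, for infinitely many $k$,
$$|u(kF_s)|\le C\quad\text{for all }s\in[0,1]. \tag{3}$$
Put $m=2C+1$. Let $y$ be a chord of $kF_s$ whose action has absolute value at most $C$. The function $h$ is constant along $y$, and $y$ is a chord of $\eta h$, where
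$$\eta=k\rho'(h(y)-s)\ge0 .$$

We claim that $\eta\ge m$ once $k$ is large, uniformly in $s$ and $y$. If $\eta<m$, then by (1) the chord lies in a fixed compact set and has bounded speed. So $|Q(y)|\le C'$, with $C'$ independent of $k$, $s$ and $y$. The bound on the action gives
$$|\rho(h(y)-s)|\le (C+C')/k\le\tfrac12$$
for large $k$. But $\rho'$ has a positive lower bound $\kappa$ on $\{|\rho|\le\frac12\}$. So $m>\eta\ge k\kappa$, which is impossible for large $k$. This proves the claim.

Along $y$ we have $\partial_s(kF_s)=-\eta$. For large $k$ satisfying (3), Proposition 2.1(b) therefore gives $u(kF_1)-u(kF_0)\le-m<-2C$. This contradicts (3). ∎

**Proposition 3.2.** *Compact subsets of $M$ have the following properties.*

- **(S1)** *The empty set is small. Subsets of small sets are small. Every small set has a small compact neighbourhood.*
- **(S2)** *Any two large sets intersect.*
- **(S3)** *$M$ is not the union of two small sets.*
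- **(S4)** *A finite disjoint union of small sets is small.*
- **(S5)** *Smallness is preserved by $\operatorname{Ham}(M)$.*

*Proof.* (S1) is immediate, using $F=-1$ for the empty set. (S5) follows from Lemma 2.3.

(S2) If $A\cap B=\varnothing$, choose a smooth $F:M\to[-1,1]$ equal to $1$ near $A$ and to $-1$ near $B$. Then $F$ and $-F$ are test functions for $A$ and $B$. The values $U(F)$ and $U(-F)=-U(F)$ cannot both be $+\infty$.

(S3) Suppose that $M=A\cup B$ with $A,B$ small. Lemma 3.1 gives test functions $F,G$ with $U(F)=U(G)=-\infty$. At every point one of them equals $1$, so $F\ge-G$. Then $U(F)\ge-U(G)=+\infty$, a contradiction.

(S4) Let $A,B$ be disjoint, with test functions $F,G$ such that $U(F),U(G)<+\infty$. Choose smooth $f,g:M\to[0,1]$ with disjoint supports, equal to $1$ near $A$ and $B$ respectively, with $2f-1\le F$ and $2g-1\le G$. Then $2f+2g-1$ is a test function for $A\cup B$. By Proposition 2.1(c),
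$$u\big(k(2f+2g-1)\big)\le\max\big(u(2kf),u(2kg)\big)-k\le\max\big(u(kF),u(kG)\big).$$
So $A\cup B$ is small. Induction finishes the proof. ∎

## 4. Generic Liouville tori are negligible

Let $\Phi:M\to\mathbb R^2$ be involutive. Call $b\in\mathbb R^2$ *negligible* if it has an open neighbourhood $D'$ such that
$$\sup_k\big|u(k\,g\circ\Phi)-u(k\,g'\circ\Phi)\big|<\infty$$
whenever $g,g'\in C^\infty(\mathbb R^2)$ and $g-g'$ is compactly supported in $D'$.

**Proposition 4.1.** *The base point of $W$ can be chosen so that, for every involutive $\Phi:M\to\mathbb R^2$, almost every $b\in\mathbb R^2$ is negligible. If $W$ is flat, every base point works.*

If $W$ is flat, Bieberbach's theorem gives a finite cover of $M$ that is a torus. Passing to it does not change the lifted functions. So in the flat case we assume in this section that $\Gamma$ is a lattice of translations.

### Choice of the base point

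The group $\Gamma$ is countable and torsion-free. Let $\Lambda\subset\Gamma$ be a homomorphic image of $\mathbb Z^2$. It is free abelian of rank $r\le2$. By the flat torus theorem [BH, Theorem II.7.1], $\Lambda$ preserves an $r$-dimensional totally geodesic flat $P_\Lambda\subset W$ and acts on it cocompactly. Fix one such flat for each $\Lambda$.

If $W$ is not flat, write $W=W_1\times W_2$, where $W_1$ is $\mathbb B^1$ or $\mathbb B^2$ and $W_2$ may be a point. Since $W_1$ has strictly negative curvature, a tangent plane of curvature zero projects to a subspace of $TW_1$ of dimension at most one. So the projection of $P_\Lambda$ to $W_1$ lies in some geodesic line $c_\Lambda$.

Choose the base point so that its $W_1$-component lies on none of the countably many lines $c_\Lambda$. This choice does not depend on $\Phi$.

### Sheets

Let $D$ be an open disc whose closure consists of regular values of $\Phi$. By the Liouville–Arnold theorem, $\Phi^{-1}(D)$ is a finite, possibly empty, disjoint union of copies of $\mathbb T^2\times D$, fibred by Lagrangian tori.

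Call the connected components of $(\Phi\circ\pi)^{-1}(D)$ *sheets*. For a sheet $S$ and $Z\subset D$, put $S_Z=S\cap(\Phi\circ\pi)^{-1}(Z)$.

The stabilizer $\Lambda$ of $S$ in $\Gamma$ is the image of the fundamental group of a torus fibre. Both $S$ and $P_\Lambda$ are unions of the $\Lambda$-translates of a bounded set. So they are at finite Hausdorff distance from each other.

Call a sheet *exceptional* if $S\cap(-S)\neq\varnothing$.

**Lemma 4.2.** *Only finitely many sheets are exceptional.*

*Proof.* There are finitely many $\Gamma$-orbits of sheets. So there is an $R$ such that every sheet $S$ is at Hausdorff distance less than $R$ from some flat $P$.

Suppose that $y,-y\in S$. The distance to $P$ is a convex function, and $0$ is the midpoint of $y$ and $-y$. Hence $d(0,P)<R$, and $S$ meets the ball of radius $2R$ about $0$. By proper discontinuity, only finitely many sheets meet this ball. ∎

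**Lemma 4.3.** *Let $S$ be a sheet. For all but countably many $b\in D$ there are a neighbourhood $D'\subset D$ of $b$ and a tame $\theta$ such that*
$$\theta(S_{D'})\cap\big(-\theta(S_{D'})\big)=\varnothing .$$

*Proof.* Let $\Lambda$ be the stabilizer of $S$.

**Case 1: $W$ is not flat, or $\Lambda$ has rank at most one.** We first find a splitting $W=W_1\times W_2$, a closed set $T\subset W_1$ with $S\subset T\times W_2$, and a non-zero linear function $\ell$ on $W_1$ such that
$$T\cap\{\ell\le c\}\ \text{ is compact for every }c\in\mathbb R. \tag{4}$$

If $W$ is flat, let $W_2$ be a complex line containing $\Lambda$, and let $W_1$ be its orthogonal complement. We can then take $T$ compact and $\ell$ arbitrary.

If $W$ is not flat, use the splitting above, and let $T$ be a closed metric neighbourhood of $c_\Lambda$ of sufficiently large radius. In the ball model, $T$ accumulates on the boundary sphere only at the endpoints $\xi_\pm$ of $c_\Lambda$. A geodesic is determined by its endpoints, and $c_\Lambda$ misses $0$, so $\xi_+\ne-\xi_-$. Thus $\ell=\langle\xi_++\xi_-,\cdot\rangle$ is positive at both $\xi_+$ and $\xi_-$. Our identification of $W_1$ with a vector space is radial. Hence $\ell\to+\infty$ at infinity in $T$, which is (4).

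Now choose $v\in W_1$ with $\ell(v)+\min_T\ell>0$. Let $K$ be the linear Hamiltonian on $W_1$ whose time-one map is translation by $v$. Put $K_r(y)=\chi(y/r)K(y)$, where $\chi$ is compactly supported and equal to $1$ near $0$.

The Euclidean gradient of $K_r$ is bounded independently of $r$. So its time-one map changes $\ell$ by at most a constant $C$ independent of $r$. Points of $T$ with $\ell>C$ are therefore sent into $\{\ell>0\}$. For large $r$, the compact set $T\cap\{\ell\le C\}$ is translated by $v$, so it too is sent into $\{\ell>0\}$.

Let $\theta$ be the product of this compactly supported map with $\mathrm{id}_{W_2}$. It is tame, and $\theta(S)\subset\{\ell>0\}$. So $D'=D$ works for every $b$.

**Case 2: $W$ is flat and $\Lambda$ has rank two.** The fundamental group of a torus fibre maps isomorphically onto $\Lambda$. Let $a_1,a_2$ be a basis of $\Lambda$. The inclusion of the fibre in $M$ is homotopic to the linear map determined by $a_1,a_2$. Since the fibre is Lagrangian, $\omega(a_1,a_2)=0$.

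Extend $a_1,a_2$ to a symplectic basis. This identifies $W/\Lambda$ with $T^*\mathbb T^2$, and $y\mapsto-y$ descends to $(q,p)\mapsto(-q,-p)$. The open set $S/\Lambda$ is fibred by embedded Lagrangian tori $L_b$, $b\in D$. Each projection $L_b\to\mathbb T^2$ is an isomorphism on $\pi_1$.

Let $I(b)\in\mathbb R^2$ be the periods of $p\,dq$ over the cycles of $L_b$ corresponding to $a_1,a_2$. These are action variables, so $I$ is a local diffeomorphism by the Liouville–Arnold theorem. In particular, $I^{-1}(0)$ is countable.

Suppose that $I(b)\ne0$. The translate of $L_b$ by $-I(b)$ in the $p$-direction is exact. By the theorem of [DGI], some Hamiltonian isotopy carries $L_b$ to $\mathbb T^2\times\{I(b)\}$. After a cutoff, we may assume that this isotopy is compactly supported.

The torus $\mathbb T^2\times\{I(b)\}$ lies in $\{p\cdot I(b)>0\}$. So do the images of $L_{b'}$ for all $b'$ in a neighbourhood $D'$ of $b$. This region is disjoint from its negative. The lift of the isotopy to $W$ is tame and has the required property. ∎

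### Proof of Proposition 4.1

By Sard's theorem, almost every point of $\mathbb R^2$ lies in one of countably many discs $D$ as above. Fix such a disc. For all but countably many $b\in D$, there is a neighbourhood $D'$ of $b$ for which Lemma 4.3 holds for each of the finitely many exceptional sheets $S$, with a tame map $\theta_S$. We show that such a $b$ is negligible.

Let $g'-g$ be compactly supported in $D'$. Put $H=k\,g\circ\Phi\circ\pi$ and $H'=k\,g'\circ\Phi\circ\pi$. For each sheet $S$, let $h_S$ be the smooth function equal to $H'-H$ on $S$ and to zero elsewhere. Consider the Hamiltonians
$$K=H+\sum_St_Sh_S,\qquad t_S\in[0,1].$$
For fixed $k$ they are admissible, with uniform bounds. Each is locally a function of $\Phi\circ\pi$. Its flow therefore preserves $\Phi\circ\pi$, and hence every set $S_{D'}$. We pass from $H$ to $H'$ by raising the parameters $t_S$ from $0$ to $1$.

First raise the parameters of all non-exceptional sheets simultaneously. A chord that meets a sheet lies in it, and has endpoints $y(0)$ and $-y(0)$. So no chord meets a non-exceptional sheet. By Proposition 2.1(b), $u$ does not change.

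Next raise the parameters of the exceptional sheets one at a time. For such a sheet $S$, the flow of $K\circ\theta_S^{-1}$ preserves $\theta_S(S_{D'})$, and this set is disjoint from its negative. So no chord of $K\circ\theta_S^{-1}$ meets it. By Proposition 2.1(b), raising $t_S$ does not change $u(K\circ\theta_S^{-1})$. By Lemma 2.3, it changes $u(K)$ by at most $2C_{\theta_S}$.

Thus
$$|u(H')-u(H)|\le2\sum_{S\text{ exceptional}}C_{\theta_S},$$
and this bound does not depend on $k$. ∎

## 5. The quasi-states

Fix a base point as in Proposition 4.1.

**Proposition 5.1.** *Every involutive map $\Phi:M\to\mathbb R^2$ has exactly one large fibre.*

*Proof.* Uniqueness follows from (S2). For existence, call a compact set $Z\subset\mathbb R^2$ *$\Phi$-small* if $\Phi^{-1}(Z)$ is small. We first prove the following.

$(*)$ *Let $b$ be negligible, with neighbourhood $D'$, and let $\Delta\subset D'$ be a closed disc. If $Z$ is $\Phi$-small, then so is $Z\cup\Delta$.*

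Let $F$ be a test function for $\Phi^{-1}(Z)$ with $U(F)<+\infty$. It equals $1$ on an open set $O\supset\Phi^{-1}(Z)$. The compact set $\Phi(M\setminus O)$ is disjoint from $Z$. Choose a smooth $g:\mathbb R^2\to[-1,1]$ equal to $-1$ on this set and to $1$ near $Z$. Then $g\circ\Phi\le F$, so $U(g\circ\Phi)<+\infty$.

Let $\psi:\mathbb R^2\to[0,1]$ be smooth, compactly supported in $D'$, and equal to $1$ near $\Delta$. Put $g'=g+(1-g)\psi$. Then $g'\circ\Phi$ is a test function for $\Phi^{-1}(Z\cup\Delta)$. Since $b$ is negligible, $U(g'\circ\Phi)<+\infty$. This proves $(*)$.

Now suppose that all fibres are small. By (S1) and compactness, there is a $\delta>0$ such that every closed square of side $\delta$ is $\Phi$-small. By Proposition 4.1, some translate of the grid $\delta\mathbb Z^2$ has only negligible vertices. Colour its squares as a checkerboard, and keep the finitely many squares that meet $\Phi(M)$. Around each of their vertices choose a closed disc as in $(*)$.

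Remove the interiors of these discs from the black squares. Distinct black squares meet only at vertices, so what remains is a finite disjoint union of $\Phi$-small compact sets. By (S4) it is $\Phi$-small. By $(*)$ it remains so when we add the closed discs one at a time. Hence the union of the black squares is $\Phi$-small.

The same holds for the white squares. So $M$ is the union of two small sets, contradicting (S3). ∎

### Proof of Theorem A

For $F\in C^\infty(M)$, apply Proposition 5.1 to $(F,0)$. Define $\zeta(F)$ to be the unique number $c$ for which $F^{-1}(c)$ is large. A compact set containing a large set is large. Therefore
$$F\equiv c\text{ on some large set}\quad\Longrightarrow\quad\zeta(F)=c. \tag{5}$$
In particular $\zeta(1)=1$, $\zeta(F+c)=\zeta(F)+c$, and $\zeta(F^2)=\zeta(F)^2$.

*Quasi-linearity.* If $\{F,G\}=0$, the map $(F,G)$ has a large fibre, over some point $(b_1,b_2)$. By (5),
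$$\zeta(F)=b_1,\qquad\zeta(G)=b_2,\qquad\zeta(F+\lambda G)=b_1+\lambda b_2 .$$

*Monotonicity.* By (S2), the large level sets of $F$ and $G$ have a common point $x$. If $F\le G$, then $\zeta(F)=F(x)\le G(x)=\zeta(G)$.

It follows that $\zeta$ is $1$-Lipschitz in the uniform norm. It extends by continuity to a symplectic quasi-state on $C(M)$ with property 1. Property 2 follows from (S5).

By (S2) and (S5), displaceable compact sets are small. If a smooth $F$ has displaceable support, all its non-zero level sets are therefore small, and $\zeta(F)=0$. A displaceable compact set has a displaceable neighbourhood, so property 3 follows for continuous $F$ by approximation.

Finally, take a finite partition of unity $\{f_j\}$ with displaceable supports. Then $\sum\zeta(f_j)=0$, whereas $\zeta(\sum f_j)=1$. So $\zeta$ is not linear. ∎

### Proof of Corollary C

Let $\Phi=(\Phi_1,\dots,\Phi_m)$ be involutive. Put $b_j=\zeta(\Phi_j)$ and $H=\sum_j(\Phi_j-b_j)^2$. The summands commute, and $\zeta$ vanishes on each of them. So $\zeta(H)=0$, which means that the fibre $K_\Phi=H^{-1}(0)=\Phi^{-1}(b_1,\dots,b_m)$ is large. The corollary follows from (S2) and (S5). ∎

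### Proof of Theorem B

Write $M=\mathbb C^2/\Gamma$, and let $\zeta_0$ be the quasi-state constructed with base point $0$. Put
$$\zeta_x(F)=\zeta_0\big(F(\cdot+x)\big).$$
Translations are symplectic and normalize $\operatorname{Ham}(M)$, so each $\zeta_x$ satisfies Theorem A. The Lipschitz property makes $\zeta_x(F)$ continuous in $x$.

(1) We may assume that $x=0$. The characters $\ell_j$ lift to commuting linear functions on $\mathbb C^2$. For smooth $f$, these linear functions are constant along every chord of any multiple of $f\circ\ell$. They are also odd, so they vanish along the chord. Proposition 2.1(b), applied to the family $sk\,f\circ\ell$, gives
$$u(k\,f\circ\ell)=kf(0).$$
Every test function for $\ell^{-1}(0)$ dominates some $f\circ\ell$ with $f(0)=1$. Hence $\ell^{-1}(0)$ is large. The assertion follows from (5) and continuity.

(2) Averaging preserves the quasi-state axioms, Hamiltonian invariance, and vanishing on functions with displaceable support. So $\zeta_\nu=\int\zeta_x\,d\nu(x)$ is a non-linear symplectic quasi-state.

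By part (1), $\zeta_\nu$ agrees with integration against $\nu$ on $\cos2\pi\ell$ and $\sin2\pi\ell$, for every character $\ell$. Thus $\zeta_\nu$ determines the Fourier coefficients of $\nu$, and hence $\nu$ itself.

For Haar measure, $\zeta_\nu$ is also translation-invariant. Paths of translations realize every flux class, so every element of $\operatorname{Symp}_0(M)$ is the composition of a translation and a Hamiltonian diffeomorphism. This gives $\operatorname{Symp}_0(M)$-invariance.

(3) The hypothesis is that of the obstruction in [D]. It gives integer combinations $\ell_j$ of $a$ and $b$ such that $\delta_j=\{\ell_j,c\}$ is non-zero and tends to zero. Put
$$F_j=\cos2\pi\ell_j,\qquad G=\cos2\pi c .$$
Then $\|\{F_j,G\}\|_\infty\le4\pi^2|\delta_j|$, and $\zeta_0(F_j)=\zeta_0(G)=1$ by part (1).

On the set $\{F_j+G\ge\frac32\}$, both $\ell_j$ and $c$ take values in $[-\frac16,\frac16]\subset\mathbb R/\mathbb Z$. Choose a smooth $h:\mathbb R/\mathbb Z\to\mathbb R$ with $h'=\frac12$ on this interval. On that set, the time-one map of $h(c)/\delta_j$ shifts $\ell_j$ by $\frac12$. So the set is displaceable, and hence small. Therefore $\zeta_0(F_j+G)<\frac32$. ∎
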